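\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\newcommand{\Lcal}{\mathscr{L}}
\newcommand{\Rcal}{\mathscr{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Dbar}{\overline{\mathbb{D}}}

\begin{document}
\title[]{Hilbert's tenth problem and the simultaneous stabilization of linear systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 93D15; Secondary: 03D35, 11U05, 30H05}
\keywords{Simultaneous stabilization, Hilbert's tenth problem, undecidability, holomorphic functions, Schottky's theorem}

\begin{abstract}
A long-standing problem in control theory is to decide whether finitely many given linear systems can be stabilized by a single feedback controller. We reduce Hilbert's tenth problem to this question, and conclude that it is undecidable, already for systems with two inputs.
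\end{abstract}

\maketitle


\section{Introduction}

The simultaneous stabilization problem asks for a way to determine whether finitely many linear systems admit a common stabilizing feedback controller. It goes back to the 1982 papers of Saeks and Murray \cite{SM} and of Vidyasagar and Viswanadham \cite{VV}, where the case of two systems is reduced to the effective criterion of Youla, Bongiorno, and Lu \cite{YBL}. If the order of the controller is bounded in advance, the problem is decidable by Tarski's theorem \cite{Tarski, ABJ}, although NP-hard \cite{BT1}. Without such a bound, the main negative result is due to Blondel and Gevers \cite{BG}: already for three scalar systems, no criterion can consist of a finite combination of rational operations, sign tests, and logical connectives. Their obstruction is a computable transcendental constant, so it does not rule out an algorithm. To our knowledge, the existence of an algorithm has remained open; see \cite{Blondel, BT2} for accounts of the problem.

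Undecidability results for rings of functions are usually derived from the theorem of Davis, Putnam, Robinson, and Matiyasevich \cite{DPR, Matiyasevich} that Hilbert's tenth problem over $\Z$ is unsolvable. For rings of rational functions there are many such results, for instance \cite{Denef, MBS}. They rest on equations with rigid sets of solutions, whereas stability survives small perturbations of the controller and therefore cannot distinguish rational functions from transcendental ones. Closer to our situation is the work on rings of entire functions \cite{CGFPPV, GFP, Pasten}, and especially Pasten's theorem \cite{Pasten} on entire functions of bounded order, whose proof is our starting point.

Here we show that simultaneous stabilization is undecidable. Let us first recall the terminology (cf.\ \cite{Vidyasagar}). We write $\D(s)$ and $\Dbar(s)$ for the open and closed discs of radius $s$ centered at $0$, and we work in discrete time, with the variable $z$ standing for the unit delay. A \emph{plant} with $p$ inputs and $N$ outputs is an $N\times p$ matrix $P$ over $\Q(z)$ with no pole at $0$, and a \emph{controller} for it is a $p\times N$ matrix $C$ over $\R(z)$ with no pole at $0$. When $\det(I+CP)$ is not identically zero, the closed loop is described by the matrix
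$$
H(P,C)=\begin{pmatrix} I\\ P\end{pmatrix}(I+CP)^{-1}\begin{pmatrix} I& C\end{pmatrix}.
$$
One says that $C$ \emph{stabilizes} $P$ if $H(P,C)$ is defined and has no poles in $\Dbar(1)$. The degree of a rational function is the larger of the degrees of its numerator and denominator. We prove the following.

\begin{theorem}\label{ThmMain1}
Let $0<\rho<1$ be a rational number. There is an algorithm that takes a polynomial $D\in\Z[X_1,\dots,X_n]$ and returns plants $P_0,\dots,P_k$, with two inputs and the same number $N$ of outputs, such that:
\begin{itemize}
\item[(i)] if $D$ has a zero in $\Z^n$, then some controller with entries in $\Q[z]$ stabilizes every $P_j$; and
\item[(ii)] if $D$ has no zero in $\Z^n$, then there is no matrix $C$ of meromorphic functions on $\D(\rho)$ for which every $H(P_j,C)$ is defined and holomorphic on $\D(\rho)$.
\end{itemize}
The numbers $k$ and $N$, and the degrees of the entries of the $P_j$, are bounded in terms of $\rho$, $n$, and $\deg D$.
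\end{theorem}

\begin{theorem}\label{ThmMain2}
No algorithm decides whether finitely many given plants are stabilized by a common controller. This remains true for plants with two inputs, with the number of plants, the number of outputs, and the degrees of the entries bounded by a suitable absolute constant. Furthermore, there is no computable function of the plants that bounds the degree of some common stabilizing controller whenever one exists.
\end{theorem}

Our plants have no pole at $z=1$ either, so the substitution $z=(s-1)/(s+1)$ gives Theorem \ref{ThmMain2} for proper systems in continuous time as well. On the way we also obtain a result on the analogue of Hilbert's tenth problem over the language $\Lcal_z=\{0,1,z,+,\cdot,=\}$; see \cite{PZ} for background.

\begin{theorem}\label{ThmMain3}
Let $\Omega\subseteq \C$ be a bounded domain containing $0$. Let $\Rcal$ be a ring of holomorphic functions on $\Omega$ that contains every element of $\Q(z)$ without poles in $\overline{\Omega}$. Then the positive existential $\Lcal_z$-theory of $\Rcal$ is undecidable. This applies to $H^\infty$, to the disc algebra, and to the ring of functions holomorphic near the closed unit disc.
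\end{theorem}

The idea that we take from \cite{Pasten} is the following. Holomorphic solutions of a Pell equation involve an exponential factor. A growth bound forces its exponent to be a polynomial, and a divisibility condition then forces integrality at the zeros of the divisor. We apply this to the split Pell equation $XY=1$, that is, to units. In \cite{Pasten} the growth bound is part of the definition of the ring, while here it has to be extracted from the mere absence of zeros. We do this with the theorems of Schottky and Harnack, at the cost of obtaining the conclusions only up to a controlled error. The exponent turns out to be nearly linear, so the Galois-theoretic step of \cite{Pasten} is not needed.

We point out that Theorem \ref{ThmMain1} is not about systems on the verge of instability. Consider the supremum of the radii $s$ such that some controller leaves all the closed loops without poles in $\D(s)$; its inverse is the best common rate of exponential decay. It is larger than $1$ in case (i) and at most $\rho$ in case (ii), so it cannot be computed even up to a constant factor. On the other hand, our construction uses two inputs and a large number of plants. It does not settle the case of one input, nor that of three plants.


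\section{Zero-free functions and inequalities}

We need three classical facts. The first is a case of Schottky's theorem (see Chapter XII of \cite{Conway}), which was applied to simultaneous stabilization in \cite{BGMR}.

\begin{theorem}[Schottky]\label{ThmSchottky}
There is an integer $\gamma\ge 1$ such that every holomorphic function $f$ on $\D(2)$ that vanishes at $0$ and omits the values $1$ and $-1$ satisfies $|f|\le \gamma$ on $\Dbar(1)$.
\end{theorem}

We fix such an integer $\gamma$ once and for all. The other two facts are immediate from the Poisson formula.

\begin{theorem}[Carath\'eodory, Harnack]\label{ThmHarnack}
Let $\Phi=\sum_{j\ge 0}c_jz^j$ be holomorphic on $\D(1)$ with $\Re\,\Phi\ge 0$, and let $M=\Re\,\Phi(0)$. Then $|c_j|\le 2M$ for every $j\ge 1$, and $\Re\,\Phi\ge M/3$ on $\Dbar(1/2)$.
\end{theorem}

Schottky's theorem lets us impose an inequality by forbidding zeros.

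\begin{lemma}[Domination]\label{LemmaDom}
Let $s>0$ and $\lambda\ge \gamma/s$. Let $a$ and $b$ be holomorphic on $\D(2s)$, and suppose that the three functions
\begin{equation}\label{EqnThree}
a,\qquad a+\lambda zb,\qquad a-\lambda zb
\end{equation}
have no zeros in $\D(2s)$. Then $|b|\le |a|$ on $\Dbar(s)$.
\end{lemma}
\begin{proof}
The function $f=\lambda zb/a$ is holomorphic on $\D(2s)$, vanishes at $0$, and omits $\pm1$. Theorem \ref{ThmSchottky}, applied to $f(sz)$, gives $|f|\le\gamma$ on $\Dbar(s)$. Thus $|b/a|\le \gamma/(\lambda s)\le 1$ on the circle $|z|=s$, and we conclude by the maximum principle.
\end{proof}

In the opposite direction, it is clear that none of the functions \eqref{EqnThree} vanishes at a point where $\lambda|zb|<|a|$.


\section{Growth of holomorphic units}

In this section and the next one, $R\ge 2$ is a fixed integer and
\begin{equation}\label{EqnConstants}
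A=200R^2,\qquad B=96R,\qquad r=\frac{1}{100R}.
\end{equation}
Note that $Ar=2R$ and $48Ar^2\le 1$. We say that a holomorphic function $u$ on $\D(1)$ is \emph{almost exponential} if $u=e^{\psi}$ for a holomorphic function $\psi$ with $\psi(0)=0$ such that, writing $L=u'(0)=\psi'(0)$, we have
\begin{equation}\label{EqnAlmost}
|\psi(z)-Lz|\le B\,|L|\,|z|^2\quad\mbox{ for }|z|\le 1/2.
\end{equation}
The following lemma replaces the growth estimate for solutions of the Pell equation used in \cite{Pasten}.

\begin{lemma}[Growth]\label{LemmaGrowth}
Let $u$ and $w$ be holomorphic functions without zeros on $\D(1)$, with $u(0)=1$ and $w(r)=1$. Suppose that
$$
|w|\le |u|^{A}\quad\mbox{and}\quad |w|\le |u|^{A-1}\quad\mbox{on }\D(1).
$$
Then $u$ is almost exponential.
\end{lemma}
\begin{proof}
Write $u=e^\psi$ with $\psi(0)=0$ and $w=e^\omega$, and let $L=\psi'(0)$. The functions
$$
\Phi_1=A\psi-\omega\quad\mbox{and}\quad \Phi_2=(A-1)\psi-\omega
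$$
have non-negative real part. At $0$ both real parts are equal to $M=-\log|w(0)|$. Since $\psi=\Phi_1-\Phi_2$, Theorem \ref{ThmHarnack} shows that the Taylor coefficients of $\psi$ have modulus at most $4M$. Hence
\begin{equation}\label{EqnTaylor}
|\psi(z)-Lz|\le \frac{4M|z|^2}{1-|z|}\le 8M|z|^2\quad\mbox{ for }|z|\le 1/2.
\end{equation}

It remains to bound $M$ in terms of $|L|$. As $w(r)=1$, we have $\Re\,\Phi_1(r)=A\,\Re\,\psi(r)$. Theorem \ref{ThmHarnack} and \eqref{EqnTaylor} now give
$$
\frac{M}{3A}\le \Re\,\psi(r)\le |L|r+8Mr^2\le |L|r+\frac{M}{6A}.
$$
Therefore $M\le 6Ar|L|=12R|L|$, and \eqref{EqnAlmost} follows from \eqref{EqnTaylor}.
\end{proof}

The hypotheses are satisfied by explicit polynomials, with room to spare and on a much larger disc.

\begin{lemma}\label{LemmaExamples}
For an integer $\nu\ge 1$, let $u=(1+z/(2R))^\nu$ and $w=(u/u(r))^A$. Then $u$ and $w$ belong to $\Q[z]$, have no zeros in $\Dbar(R)$, and satisfy $u(0)=w(r)=1$. Moreover,
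$$
|w|\le (3/4)^\nu\,|u|^{A}\quad\mbox{and}\quad |w|\le (3/4)^\nu\,|u|^{A-1}\quad\mbox{on }\Dbar(R).
$$
\end{lemma}
\begin{proof}
Only the inequalities need an argument. Since $r/(2R)=1/A$, we have $u(r)^A=(1+1/A)^{A\nu}\ge 2^\nu$, so that $|w|\le 2^{-\nu}|u|^A$. Finally, $|u|\le (3/2)^\nu$ on $\Dbar(R)$.
\end{proof}


\section{Integer values of certain quotients}

If $u(0)=1$ and $\ell$ is a positive integer, the function $1+u+\dots+u^{\ell-1}=(u^\ell-1)/(u-1)$ takes the value $\ell$ at $0$. This is the analogue of the evaluation of Chebyshev polynomials by which Denef \cite{Denef} recovers the integers from a Pell equation. For almost exponential functions there is an approximate converse.

\begin{lemma}[Integrality]\label{LemmaInt}
Let $u$ and $v$ be almost exponential, and suppose that $v-1=(u-1)g$ with $g$ holomorphic on $\D(1)$. Let $L=u'(0)$ and $\xi=g(0)$. If $|L|\ge 100B$, then there is an integer $\ell$ with
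$$
|\xi-\ell|\le \frac{16B\,|\xi|}{|L|}.
$$
\end{lemma}
\begin{proof}
Write $u=e^\psi$ and $v=e^\chi$ as in the definition of an almost exponential function, and note that $v'(0)=\xi L$. On the disc $|z|\le 7/|L|$, which is contained in $\Dbar(1/2)$, the estimate \eqref{EqnAlmost} gives
\begin{equation}\label{EqnSmallDisc}
|\psi(z)-Lz|\le \frac{49B}{|L|}\quad\mbox{and}\quad |\chi(z)-\xi Lz|\le \frac{49B\,|\xi|}{|L|}.
\end{equation}
On the boundary of this disc we have $|Lz-2\pi i|\ge 7-2\pi>1/2>49B/|L|$. By Rouch\'e's theorem, the disc contains a point $z_0$ with $\psi(z_0)=2\pi i$.

Then $u(z_0)=1$, and the divisibility hypothesis gives $v(z_0)=1$. So $\chi(z_0)=2\pi i\ell$ for an integer $\ell$. Using \eqref{EqnSmallDisc} at $z_0$ we obtain
$$
2\pi|\ell-\xi|=|\chi(z_0)-\xi\psi(z_0)|\le |\chi(z_0)-\xi Lz_0|+|\xi|\cdot|Lz_0-\psi(z_0)|\le \frac{98B\,|\xi|}{|L|}.
$$
The result follows because $98<32\pi$.
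\end{proof}


\section{Zero-free values of polynomials}

We can now translate a Diophantine equation into the condition that a single function has no zeros.

\begin{lemma}\label{LemmaKey}
Let $0<\rho<1$ be rational. From $D\in\Z[X_1,\dots,X_n]$ one can compute a non-zero polynomial $F\in \Q[z,Y_1,\dots,Y_m]$ such that:
\begin{itemize}
\item[(i)] if $D$ has a zero in $\Z^n$, then there are $y_1,\dots,y_m\in\Q[z]$ for which $F(z,y_1,\dots,y_m)$ has no zeros in $\Dbar(1)$; and
\item[(ii)] if there are holomorphic functions $y_1,\dots,y_m$ on $\D(\rho)$ for which $F(z,y_1,\dots,y_m)$ has no zeros in $\D(\rho)$, then $D$ has a zero in $\Z^n$.
\end{itemize}
Both $m$ and the total degree of $F$ are bounded in terms of $\rho$, $n$, and $\deg D$.
\end{lemma}
\begin{proof}
Let $R=\lceil 2/\rho\rceil$, and define $A$, $B$, $r$ by \eqref{EqnConstants}. It is enough to prove the statement with $\Dbar(R)$ in place of $\Dbar(1)$ and $\D(2)$ in place of $\D(\rho)$, since we can then substitute $Rz$ for $z$. After replacing each variable of $D$ by a difference of two new variables, we may also assume that if $D$ has an integer zero, then it has one with positive coordinates.

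Let $d=\max\{1,\deg D\}$, let $\|D\|$ be $1$ plus the sum of the absolute values of the coefficients of $D$, and put
$$
T=100\cdot 2^d\, d\,\|D\|\,B.
$$
The variables $Y_1,\dots,Y_m$ will be called $f_j,g_j,h_j$ for $0\le j\le n$. We define
$$
u_0=1+zg_0,\qquad u_j=1+(u_0-1)g_j\quad (1\le j\le n),
$$
$$
w_j=1+(z-r)h_j,\qquad x_j=g_j+zf_j\quad (0\le j\le n).
$$
Let $\mathcal{S}$ be the following list of pairs $(a,b)$ of polynomials:
\begin{align}
&(u_j^{A},\,w_j),\quad (u_j^{A-1},\,w_j) &&(0\le j\le n);\label{EqnPairs1}\\
&(x_0,\,T),\quad (x_0,\,Tx_j^d) &&(1\le j\le n);\label{EqnPairs2}\\
&(1,\,2D(x_1,\dots,x_n)).\label{EqnPairs3}
\end{align}
We take
$$
F=w_0\cdots w_n\prod_{(a,b)\in \mathcal{S}}a\,(a+\gamma zb)(a-\gamma zb).
$$
No factor vanishes identically at $z=0$, so $F\ne 0$. The bounds on $m$ and on the degree are clear.

Let us prove (i). Let $(\ell_1,\dots,\ell_n)$ be a zero of $D$ in positive integers, and let $\nu$ be a large integer. We choose
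$$
g_0=\frac{(1+z/(2R))^\nu-1}{z}\quad\mbox{and}\quad g_j=1+u_0+\dots+u_0^{\ell_j-1}\quad(1\le j\le n),
$$
so that $u_0=(1+z/(2R))^\nu$ and $u_j=u_0^{\ell_j}$. Next, we choose $h_j\in\Q[z]$ so that $w_j=(u_j/u_j(r))^A$, and $f_j\in \Q[z]$ so that $x_j$ is the constant $g_j(0)$. Thus $x_0=\nu/(2R)$ and $x_j=\ell_j$ for $j\ge 1$.

The functions $w_j$ and the first members $a$ of the pairs in $\mathcal{S}$ have no zeros in $\Dbar(R)$. Furthermore, for each pair the quotient $b/a$ tends to $0$ uniformly on $\Dbar(R)$ as $\nu\to\infty$. For \eqref{EqnPairs1} this is Lemma \ref{LemmaExamples}, for \eqref{EqnPairs2} it holds because $x_0\to\infty$, and in \eqref{EqnPairs3} we have $b=0$. So for large $\nu$ we have $\gamma|zb|<|a|$ on $\Dbar(R)$ for every pair, and $F$ has no zeros there.

Let us prove (ii). Suppose that $f_j,g_j,h_j$ are holomorphic on $\D(2)$ and that $F$ has no zeros in $\D(2)$. Then neither do the $u_j$ and the $w_j$, and Lemma \ref{LemmaDom} with $s=1$ gives $|b|\le|a|$ on $\Dbar(1)$ for every $(a,b)\in\mathcal{S}$. By construction $u_j(0)=w_j(r)=1$. Hence \eqref{EqnPairs1} and Lemma \ref{LemmaGrowth} show that every $u_j$ is almost exponential.

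Put $L=u_0'(0)=x_0(0)$ and $\xi_j=g_j(0)=x_j(0)$ for $1\le j\le n$, and let $X=\max\{1,|\xi_1|,\dots,|\xi_n|\}$. Evaluating the inequalities from \eqref{EqnPairs2} and \eqref{EqnPairs3} at $0$, we get
$$
|L|\ge TX^d\ge 100B\quad\mbox{and}\quad |D(\xi_1,\dots,\xi_n)|\le 1/2.
$$
Since $u_j-1=(u_0-1)g_j$, Lemma \ref{LemmaInt} provides integers $\ell_j$ with
$$
|\xi_j-\ell_j|\le \frac{16B}{TX^{d-1}}\le 1\qquad (1\le j\le n).
$$
The segment from $(\xi_j)_j$ to $(\ell_j)_j$ lies in the closed polydisc of radius $2X$, on which $\sum_j|\partial D/\partial X_j|\le d\,\|D\|\,(2X)^{d-1}$. Consequently,
$$
|D(\ell_1,\dots,\ell_n)|\le \frac12+d\,\|D\|\,(2X)^{d-1}\cdot\frac{16B}{TX^{d-1}}=\frac12+\frac{8}{100}<1.
$$
The left side is an integer, so it is $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain3}]
Fix an integer $s\ge 1$ and a rational number $0<\rho<1$ with $\D(s\rho)\subseteq\Omega\subseteq\D(s)$. Given $D$, compute $F$ as in Lemma \ref{LemmaKey}, and consider the equation
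$$
F(z/s,Y_1,\dots,Y_m)\cdot W=1
$$
in the unknowns $Y_1,\dots,Y_m,W$. After clearing denominators it has coefficients in $\Z[z]$. If $D$ has an integer zero, then (i) gives a solution in rational functions over $\Q$ without poles in $\Dbar(s)$, and these belong to $\Rcal$. Conversely, a solution in $\Rcal$ makes the first factor zero-free on $\D(s\rho)$, so $D$ has an integer zero by (ii). We conclude by the negative solution to Hilbert's tenth problem.
\end{proof}


\section{Determinants of order two}

The conditions that a plant with two inputs can impose on a controller are much more special than the one in Lemma \ref{LemmaKey}: they concern $2\times 2$ determinants, and they cannot express any exact equation. We will nevertheless simulate the evaluation of $F$, with an error that is smaller than the result. Products are encoded by parallel vectors, in the spirit of von Staudt's constructions in projective geometry.

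\begin{lemma}\label{LemmaDet}
Let $0<\rho<1$ be rational. From a non-zero $F\in\Q[z,Y_1,\dots,Y_m]$ one can compute an integer $N$ and $(N+2)\times 2$ matrices $M_1,\dots,M_k$ over $\Q[z]$, of rank $2$ at every point of $\C$, with the following properties. For a $2\times N$ matrix $K$, write $\delta_j(K)=\det\left(\begin{pmatrix}I&K\end{pmatrix}M_j\right)$.
\begin{itemize}
\item[(i)] If there are $y_1,\dots,y_m\in\Q[z]$ for which $F(z,y_1,\dots,y_m)$ has no zeros in $\Dbar(1)$, then there is $K$ with entries in $\Q[z]$ such that no $\delta_j(K)$ has a zero in $\Dbar(1)$.
\item[(ii)] If there is $K$ holomorphic on $\D(\rho)$ such that no $\delta_j(K)$ has a zero in $\D(\rho)$, then there are holomorphic functions $y_1,\dots,y_m$ on $\D(\rho/2)$ for which $F(z,y_1,\dots,y_m)$ has no zeros in $\D(\rho/2)$.
\end{itemize}
The numbers $N$ and $k$, and the degrees of the entries of the $M_j$, are bounded in terms of $m$ and the total degree of $F$.
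\end{lemma}
\begin{proof}
Let $d$ be $1$ plus the degree of $F$ in $Y_1,\dots,Y_m$. The polynomial
$$
G(z,Y_0,\dots,Y_m)=Y_0^{d}\,F(z,Y_1/Y_0,\dots,Y_m/Y_0)
$$
is homogeneous of degree $d$ in $Y_0,\dots,Y_m$ and divisible by $Y_0$. For a word $\alpha=i_1\cdots i_l$ in the letters $0,\dots,m$, write $|\alpha|=l$ and $Y^\alpha=Y_{i_1}\cdots Y_{i_l}$. Fix an expression
$$
G=\sum_{|\alpha|=d}q_\alpha(z)\,Y^\alpha\quad\mbox{with }q_\alpha\in\Q[z].
$$
Let $Q$ be an integer that is at least the sum of the absolute values of all the coefficients of all the $q_\alpha$, and put $\Lambda=6dQ+2$ and $\lambda=\lceil 2\gamma/\rho\rceil$.

We choose $N$ so that the standard basis of $\Q[z]^{N+2}$ can be labelled as
$$
e_1,\ e_2,\qquad v_i\ \ (0\le i\le m),\qquad p_\alpha,\ c_\alpha\ \ (1\le|\alpha|\le d),\qquad f,\ t,
$$
where $e_1$ and $e_2$ are the first two vectors. For the empty word we set $c_\emptyset=e_1+e_2$. Given a $2\times N$ matrix $K$ and $v\in\Q[z]^{N+2}$, let $v^{(1)}$ and $v^{(2)}$ be the two coordinates of the vector $\begin{pmatrix}I&K\end{pmatrix}v$, which we call the image of $v$. The images of $e_1$ and $e_2$ are $(1,0)$ and $(0,1)$, and choosing $K$ amounts to choosing the images of the other basis vectors. We write
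$$
[v,w]=v^{(1)}w^{(2)}-v^{(2)}w^{(1)}.
$$

Consider the following triples $(v,a,b)$ of vectors, where $0\le i\le m$, $0\le|\alpha|<d$, and $l\in\{1,2\}$:
\begin{gather}
(v_i,\ e_1,\ e_2);\label{EqnT1}\\
(e_1,\ t,\ p_{\alpha i}-c_\alpha),\quad (v_i,\ t,\ p_{\alpha i}),\quad (e_2,\ t,\ c_{\alpha i}-p_{\alpha i}),\quad (e_1+e_2,\ t,\ c_{\alpha i});\label{EqnT2}\\
\Big(e_l,\ t,\ f-\sum_{|\beta|=d}q_\beta c_\beta\Big);\label{EqnT3}\\
(e_l,\ f,\ \Lambda t).\label{EqnT4}
\end{gather}
Each triple contributes to the list $M_1,\dots,M_k$ the three matrices with columns $v$ and $a+\mu zb$, for $\mu\in\{0,\lambda,-\lambda\}$. The corresponding determinants $\delta_j(K)$ are
\begin{equation}\label{EqnBrackets}
[v,a],\qquad [v,a]+\lambda z[v,b],\qquad [v,a]-\lambda z[v,b].
\end{equation}
In every triple, $v$ is a non-zero constant vector and $a$ is a basis vector that occurs in neither $v$ nor $b$. Hence the matrices have rank $2$ everywhere. The bounds on $N$, $k$, and the degrees are clear.

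Let us prove (i). Put $y_0=1$ and then multiply $y_0,\dots,y_m$ by a common small positive rational number, so that $\lambda|y_i|<1$ on $\Dbar(1)$ for all $i$. By homogeneity, $g=G(z,y_0,\dots,y_m)$ has no zeros in $\Dbar(1)$. For a small rational $\epsilon>0$, define $K$ by the images
$$
v_i\mapsto (y_i,1),\quad p_{\alpha i}\mapsto (y^\alpha y_i,\,y^\alpha),\quad c_\alpha\mapsto (y^\alpha,y^\alpha),\quad f\mapsto (g,g),\quad t\mapsto (2\epsilon,\epsilon).
$$
It suffices to check that $\lambda|[v,b]|<|[v,a]|$ on $\Dbar(1)$ for every triple. For \eqref{EqnT1} this is the inequality $\lambda|y_i|<1$. For \eqref{EqnT2} and \eqref{EqnT3} we have $[v,b]=0$, while $[v,a]$ is one of the zero-free functions $\epsilon$, $-\epsilon$, $-2\epsilon$, $(y_i-2)\epsilon$. For \eqref{EqnT4} it holds as soon as $2\lambda\Lambda\epsilon<\min_{\Dbar(1)}|g|$.

Let us prove (ii). Lemma \ref{LemmaDom} with $s=\rho/2$, applied to \eqref{EqnBrackets}, shows that for every triple
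\begin{equation}\label{EqnDomBr}
[v,a]\ne0\quad\mbox{and}\quad |[v,b]|\le|[v,a]|\quad\mbox{at each point of }\D(\rho/2).
\end{equation}
All the estimates below are pointwise on this disc. By \eqref{EqnT1}, the functions $v_i^{(2)}$ have no zeros, and the holomorphic functions $y_i=v_i^{(1)}/v_i^{(2)}$ satisfy $|y_i|\le 1$. Let
$$
\eta=\max\{|t^{(1)}|,|t^{(2)}|\}.
$$
We have $\eta>0$, because $t^{(2)}=[e_1,t]$ does not vanish.

Now we apply \eqref{EqnDomBr} to the four triples in \eqref{EqnT2}, dividing by $v_i^{(2)}$ in the second one. This gives
$$
|p_{\alpha i}^{(2)}-c_\alpha^{(2)}|\le\eta,\quad
|y_ip_{\alpha i}^{(2)}-p_{\alpha i}^{(1)}|\le 2\eta,\quad
|c_{\alpha i}^{(1)}-p_{\alpha i}^{(1)}|\le\eta,\quad
|c_{\alpha i}^{(2)}-c_{\alpha i}^{(1)}|\le 2\eta.
$$
Thus both coordinates of the image of $c_{\alpha i}$ are within $6\eta$ of $y_ic_\alpha^{(2)}$. As $c_\emptyset$ has image $(1,1)$ and $|y_i|\le 1$, induction on the length of the word yields
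$$
|c_\alpha^{(l)}-y^\alpha|\le 6|\alpha|\eta\qquad (|\alpha|\le d,\ l=1,2).
$$
Let $g=G(z,y_0,\dots,y_m)$. Since $\sum_\beta|q_\beta|\le Q$ on the disc, the triples \eqref{EqnT3} give
$$
|f^{(l)}-g|\le \eta+6dQ\eta=(\Lambda-1)\eta\qquad (l=1,2).
$$
On the other hand, the triples \eqref{EqnT4} give $\Lambda|t^{(l)}|\le|f^{(l)}|$ for $l=1,2$. It follows that
$$
\Lambda\eta\le\max\{|f^{(1)}|,|f^{(2)}|\}\le |g|+(\Lambda-1)\eta,
$$
so $|g|\ge\eta>0$. Because $Y_0$ divides $G$, the function $y_0$ has no zeros. Hence the functions $y_i/y_0$ are holomorphic on $\D(\rho/2)$, and $F(z,y_1/y_0,\dots,y_m/y_0)=g/y_0^d$ has no zeros there.
\end{proof}


\section{Undecidability of simultaneous stabilization}

It only remains to realize the determinants of Lemma \ref{LemmaDet} by plants. The next lemma is a standard fact on coprime factorizations \cite{Vidyasagar}; we include the short proof.

\begin{lemma}\label{LemmaLoop}
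Let $U$ and $V$ be matrices over $\Q[z]$ of sizes $2\times 2$ and $N\times 2$, such that $\det U$ is not the zero polynomial and $\binom{U}{V}$ has rank $2$ at every point of $\C$. Let $P=VU^{-1}$, and let $C$ be a $2\times N$ matrix that is holomorphic near a point $z_0$. Then $H(P,C)$ is defined and holomorphic at $z_0$ if and only if $\det(U+CV)$ does not vanish at $z_0$.
\end{lemma}
\begin{proof}
Let $\Delta=U+CV$. We have $I+CP=\Delta U^{-1}$, so $H(P,C)$ is defined if and only if $\det\Delta$ is not identically zero, in which case
$$
H(P,C)=\begin{pmatrix}U\\ V\end{pmatrix}\Delta^{-1}\begin{pmatrix}I&C\end{pmatrix}.
$$
This is holomorphic at $z_0$ if $\det\Delta(z_0)\ne0$. Conversely, if $H(P,C)$ is holomorphic at $z_0$, then so is the matrix $\binom{U}{V}\Delta^{-1}$ formed by its first two columns. By the rank hypothesis, $\binom{U}{V}$ has a holomorphic left inverse near $z_0$. Hence $\Delta^{-1}$ is holomorphic at $z_0$, and $\det\Delta(z_0)\neq 0$.
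\end{proof}

With this we can prove the two main theorems.

\begin{proof}[Proof of Theorem \ref{ThmMain1}]
Given $D$, let $F$ be the polynomial of Lemma \ref{LemmaKey} for the radius $\rho/2$. Let $M_1,\dots,M_k$ be the matrices that Lemma \ref{LemmaDet} attaches to $F$ and $\rho$.

For each $j$ and each $z_0\in\{0,1\}$, the function $K_0\mapsto\delta_j(K_0)(z_0)$ on constant $2\times N$ matrices is a non-zero polynomial. Indeed, $M_j(z_0)$ has rank $2$, and the matrices $S\begin{pmatrix}I&K_0\end{pmatrix}$ with $S$ invertible are dense among all $2\times(N+2)$ matrices. So a finite search finds an integer matrix $K_0$ at which none of these $2k$ polynomials vanishes. Let $V_j$ consist of the last $N$ rows of $M_j$, let $U_j=\begin{pmatrix}I&K_0\end{pmatrix}M_j$, and define
$$
P_0=0\quad\mbox{and}\quad P_j=V_jU_j^{-1}\quad(1\le j\le k).
$$
These $N\times 2$ matrices have no poles at $0$ and $1$, so they are plants. The required bounds on $k$, $N$, and the degrees follow from those in the two lemmas. The matrix $\binom{U_j}{V_j}$ is obtained from $M_j$ by row operations, so it has rank $2$ everywhere, and for every $C$ we have
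\begin{equation}\label{EqnShift}
\det(U_j+CV_j)=\delta_j(K_0+C).
\end{equation}
Also note that $H(P_0,C)=\left(\begin{smallmatrix}I&C\\0&0\end{smallmatrix}\right)$ is holomorphic precisely where $C$ is.

Suppose that $D$ has an integer zero. Parts (i) of Lemmas \ref{LemmaKey} and \ref{LemmaDet} give a matrix $K$ over $\Q[z]$ such that no $\delta_j(K)$ has a zero in $\Dbar(1)$. By \eqref{EqnShift} and Lemma \ref{LemmaLoop}, the polynomial controller $C=K-K_0$ stabilizes all the plants. This proves (i).

Suppose now that $C$ is meromorphic on $\D(\rho)$ and that every $H(P_j,C)$ is defined and holomorphic there. Taking $j=0$ we see that $C$ is holomorphic on $\D(\rho)$. By \eqref{EqnShift} and Lemma \ref{LemmaLoop}, no $\delta_j(K_0+C)$ has a zero in $\D(\rho)$. Parts (ii) of Lemmas \ref{LemmaDet} and \ref{LemmaKey} then show that $D$ has an integer zero. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain2}]
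By \cite{DPR, Matiyasevich}, there is a polynomial $D_0\in\Z[X_0,X_1,\dots,X_n]$ such that the set of integers $a$ for which $D_0(a,X_1,\dots,X_n)$ has a zero in $\Z^n$ is not computable. Apply Theorem \ref{ThmMain1} with $\rho=1/2$ to these polynomials. The resulting plants have a common stabilizing controller if and only if $a$ belongs to that set. Their number, their size, and their degrees are bounded independently of $a$. This proves the first two assertions.

For a given integer $e$, the existence of a common stabilizing controller whose entries have degree at most $e$ is expressed by a first-order sentence over the ordered field $\R$. Hence it is decidable by Tarski's theorem \cite{Tarski}. A computable bound for $e$ would therefore give an algorithm for simultaneous stabilization, which we have just excluded.
\end{proof}


\begin{thebibliography}{99}

\bibitem{ABJ} B. D. O. Anderson, N. K. Bose, E. I. Jury, \emph{Output feedback stabilization and related problems---solution via decision methods}. IEEE Trans. Automat. Control 20 (1975), 53--66.

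\bibitem{Blondel} V. Blondel, \emph{Simultaneous stabilization of linear systems}. Lecture Notes in Control and Information Sciences 191, Springer, 1994.

\bibitem{BG} V. Blondel, M. Gevers, \emph{Simultaneous stabilizability of three linear systems is rationally undecidable}. Math. Control Signals Systems 6 (1993), 135--145.

\bibitem{BGMR} V. Blondel, M. Gevers, R. Mortini, R. Rupp, \emph{Simultaneous stabilization of three or more plants: conditions on the positive real axis do not suffice}. SIAM J. Control Optim. 32 (1994), 572--590.

\bibitem{BT1} V. Blondel, J. N. Tsitsiklis, \emph{NP-hardness of some linear control design problems}. SIAM J. Control Optim. 35 (1997), 2118--2127.

\bibitem{BT2} V. Blondel, J. N. Tsitsiklis, \emph{A survey of computational complexity results in systems and control}. Automatica 36 (2000), 1249--1274.

\bibitem{CGFPPV} D. Chompitaki, N. Garcia-Fritz, H. Pasten, T. Pheidas, X. Vidaux, \emph{The Diophantine problem for rings of exponential polynomials}. arXiv:2004.00612.

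\bibitem{Conway} J. B. Conway, \emph{Functions of one complex variable I}. Second edition, Graduate Texts in Mathematics 11, Springer, 1978.

\bibitem{DPR} M. Davis, H. Putnam, J. Robinson, \emph{The decision problem for exponential diophantine equations}. Ann. of Math. (2) 74 (1961), 425--436.

\bibitem{Denef} J. Denef, \emph{The Diophantine problem for polynomial rings and fields of rational functions}. Trans. Amer. Math. Soc. 242 (1978), 391--399.

\bibitem{GFP} N. Garcia-Fritz, H. Pasten, \emph{Hilbert's tenth problem for lacunary entire functions of finite order}. arXiv:2308.05714.

\bibitem{Matiyasevich} Yu. Matiyasevich, \emph{The Diophantineness of enumerable sets}. Dokl. Akad. Nauk SSSR 191 (1970), 279--282.

\bibitem{MBS} L. Moret-Bailly, A. Shlapentokh, \emph{Diophantine undecidability of holomorphy rings of function fields of characteristic $0$}. arXiv:0805.3458.

\bibitem{Pasten} H. Pasten, \emph{Hilbert's tenth problem for rings of holomorphic functions of bounded order}. arXiv:2406.12791.

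\bibitem{PZ} T. Pheidas, K. Zahidi, \emph{Undecidability of existential theories of rings and fields: a survey}. Contemp. Math. 270, Amer. Math. Soc., 2000, 49--105.

\bibitem{SM} R. Saeks, J. Murray, \emph{Fractional representation, algebraic geometry, and the simultaneous stabilization problem}. IEEE Trans. Automat. Control 27 (1982), 895--903.

\bibitem{Tarski} A. Tarski, \emph{A decision method for elementary algebra and geometry}. Second edition, University of California Press, 1951.

\bibitem{Vidyasagar} M. Vidyasagar, \emph{Control system synthesis: a factorization approach}. MIT Press, 1985.

\bibitem{VV} M. Vidyasagar, N. Viswanadham, \emph{Algebraic design techniques for reliable stabilization}. IEEE Trans. Automat. Control 27 (1982), 1085--1095.

\bibitem{YBL} D. C. Youla, J. J. Bongiorno, C. N. Lu, \emph{Single-loop feedback-stabilization of linear multivariable dynamical plants}. Automatica 10 (1974), 159--173.

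\end{thebibliography}

\end{document}
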